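\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}
\usepackage[left=1.2in, right=1.2in, bottom=1.5in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ca}{\operatorname{Cap}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\substep}[1]{\vspace{1ex}\noindent\textbf{#1}}

\begin{document}

\title[]{DIMENSION DROP FOR HARMONIC MEASURE AND ITS FAILURE ON BOUNDARIES OF CODIMENSION LESS THAN ONE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\ge2$ and $s>n$. We prove that if every piece of radius $R$ of the boundary of a domain in $\R^{n+1}$ can be covered by $K(R/r)^s$ balls of radius $r$, then harmonic measure has dimension at most $s-c(s-n)K^{-8}$. No lower regularity or capacity condition is needed, and the theorems of Bourgain and of Azzam are special cases. Conversely, let $D_n>n$ be the supremum of the dimensions of all harmonic measures in $\R^{n+1}$. For every $s\in(n,D_n)$ we construct a Cantor set which satisfies the covering condition up to a power of a logarithm, and whose harmonic measure is comparable to $s$-dimensional packing measure, so that there is no dimension drop. On Ahlfors regular sets in this range, the least possible drop is linear in $s-n$ and lies between two negative powers of the regularity constant.
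\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
The part of the boundary of a domain $\Omega\subset\R^{n+1}$ that is seen by its harmonic measure $\omega$ can be measured by
$$\dim\omega=\inf\{\dim_{\mathcal H}F: F\text{ Borel},\ \omega(F^c)=0\},$$
a number which does not depend on the pole. We write
$$D_n=\sup\{\dim\omega:\ \Omega\subset\R^{n+1}\text{ is a domain}\}.$$
The theorems of Makarov \cite{M85} and of Jones and Wolff \cite{JW88} give $D_1=1$. For $n\ge2$, Bourgain \cite{B87} proved that $D_n<n+1$, while the snowflakes of Wolff \cite{W95} and of Lewis, Verchota and Vogel \cite{LVV05} show that $D_n>n$. Very recently, Colbrook and Sadeghi \cite{CS26} and Badger and Jain \cite{BJ26} obtained $D_n<n+e^{-2}$. The value of $D_n$ is unknown.

One speaks of dimension drop when $\dim\omega<\dim_{\mathcal H}\partial\Omega$. Following Carleson \cite{C85}, this has been verified for many self-similar boundaries; see for instance \cite{B96}. To go beyond self-similarity, it is customary to consider compact sets $E$ which are $(s,C_0)$-Ahlfors regular, meaning that
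\begin{equation}\label{AR}
C_0^{-1}r^s\le\mathcal H^s(E\cap B(x,r))\le C_0r^s\qquad\text{for }x\in E,\ 0<r<\operatorname{diam}E.
\end{equation}
Azzam \cite{A20} showed that \eqref{AR} forces a drop when $n<s<n+1$. He reached the same conclusion for uniformly non-flat sets with $s\le n$ close to $n$, and the admissible range of $s$ in that result was quantified by Pathak \cite{P26} and by Cai and Tolsa \cite{CT26}. For $s<n$, regularity alone is not enough. Planar counterexamples were found by David, Jeznach and Julia \cite{DJJ23} for small $s$, and by Cai, Jeznach and Tolsa for all $s<1$ \cite{CJT1} and, inside a line, for all $s<1/2$ \cite{CJT2}. The last range is optimal by \cite{T24}.

The present paper concerns the range $s>n$, where the drop does occur. Azzam's proof is by compactness, and it leaves three questions open. Which part of \eqref{AR} is responsible for the drop? How large is the drop? And is it bounded below in terms of $s$ alone, as it is in the plane, where it is at least $s-1$?

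\subsection{Statement of main results}
From now on $n\ge2$. Let $K\ge1$ and $\kappa\ge0$. We say that a set $E\subset\R^{n+1}$ is \emph{$(s,K,\kappa)$-homogeneous} if, for all $x\in E$ and $0<r<R$, the set $E\cap B(x,R)$ can be covered by at most
\begin{equation}\label{hom}
K\Big(\frac Rr\Big)^s\Big(\log\frac{eR}{r}\Big)^{\kappa}
\end{equation}
balls of radius $r$. This is only an upper bound on the size of $E$, and it passes to subsets. It implies that the Assouad dimension $\dim_A E$ is at most $s$. Counting disjoint balls shows that an $(s,C_0)$-Ahlfors regular set is $(s,CC_0^2,0)$-homogeneous.

\begin{theorem}\label{thm1}
Let $\Omega\subset\R^{n+1}$ be an arbitrary domain and let $n<s\le n+1$.
\begin{itemize}
\item[(a)] If $\partial\Omega$ is $(s,K,0)$-homogeneous, then
$$\dim\omega\le s-c\,(s-n)\,K^{-8},$$
where $c>0$ depends only on $n$.
\item[(b)] If $\partial\Omega$ is $(s,K,\kappa)$-homogeneous for some $\kappa<1/8$, then $\dim\omega<s$.
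\end{itemize}
\end{theorem}

Every subset of $\R^{n+1}$ is $(n+1,C(n),0)$-homogeneous. Hence part (a) contains Bourgain's theorem, as well as Azzam's theorem for $s>n$. Our second result shows that part (b) is false for large $\kappa$. For a compact set $E$ we denote by $\omega_E$ the harmonic measure of its complement with pole at infinity, and $\mathcal P^s$ stands for packing measure.

\begin{theorem}\label{thm2}
For every $s\in(n,D_n)$ there are a Cantor set $E\subset\R^{n+1}$ and constants $C,K,\kappa<\infty$ such that $E$ is $(s,K,\kappa)$-homogeneous and
$$C^{-1}\,\mathcal P^s|_E\le\omega_E\le C\,\mathcal P^s|_E.$$
Moreover, $\omega_E(B(x,r))\ge C^{-1}r^s$ for all $x\in E$ and $0<r\le1$, and
$$\dim\omega_E=\dim_{\mathcal H}E=\dim_AE=s.$$
\end{theorem}

By the definition of $D_n$, no such set exists when $s>D_n$. Finally, consider the least possible drop on Ahlfors regular sets,
$$\Delta(s,C_0)=\inf\{s-\dim\omega_E:\ E\subset\R^{n+1}\text{ is $(s,C_0)$-Ahlfors regular}\}.$$

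\begin{theorem}\label{thm3}
Let $n<s_1<D_n$. There are $c=c(n)>0$, and $a,C>0$ depending on $n$ and $s_1$, such that for all $s\in(n,s_1]$ and $C_0\ge C$,
$$c\,(s-n)\,C_0^{-16}\le\Delta(s,C_0)\le C\,(s-n)\,C_0^{-a}.$$
\end{theorem}

\begin{corollary}
If $n<s<D_n$, the supremum of $\dim\omega_E$ over all $s$-Ahlfors regular sets equals $s$, and it is not attained. Thus, for $s>n$ with $s\ne D_n$, the drop is bounded below independently of $C_0$ if and only if $s>D_n$.
\end{corollary}

\begin{remark}
We do not claim that the exponents $8$, $1/8$ and $16$ are optimal, and the exponents $\kappa$ and $a$ in the examples are not explicit. The case $s=D_n$ of Theorem \ref{thm2} is left open.
\end{remark}

\textbf{Novelty and comparison with earlier results.}
\begin{itemize}
\item \textbf{Hypotheses and size of the drop (Theorems \ref{thm1} and \ref{thm3}):} The arguments of \cite{A20,CT26} use both inequalities in \eqref{AR}, and with them the capacity density condition. Theorem \ref{thm1} uses only a covering bound. It gives the size of the drop, with the correct order in $s-n$ and with a polynomial dependence on the constant which cannot be avoided.

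\item \textbf{Failure of the drop for $s>n$ (Theorem \ref{thm2}):} The mere equality $\dim\omega=\dim_{\mathcal H}\partial\Omega>n$ is easy to achieve by keeping only a compact set of typical points of a snowflake. The content of Theorem \ref{thm2} is that the set is homogeneous up to a logarithm and that harmonic measure is a geometric measure on all of it. This is the counterpart for $s>n$ of the examples in \cite{DJJ23,CJT1,CJT2}, where $\omega\approx\mathcal H^s|_E$. By contrast, Azzam and Mourgoglou \cite{AM18} showed that, in uniform domains satisfying a nondegeneracy condition, $\omega$ is never mutually absolutely continuous with $\mathcal H^s$ for $s>n$. See also the related work \cite{LT26}.
\end{itemize}

\subsection{Main ideas of proof}
Theorem \ref{thm1} rests on Proposition \ref{prop:key}, which says that the set where the $s$-density of $\omega$ stays bounded during $N$ consecutive scales has measure $O(((s-n)N)^{-1/3})$. Near this set the Green function decays like the distance to the power $1+s-n$. We smooth the rest of $\omega$ at the Whitney scale, a device which also appears in \cite[Lemma 2.3]{BJ26}, and obtain a smooth positive function $u$. Then we test the subharmonicity of the length of a harmonic gradient (see \cite{SW60}) against $u^{1/(1+s-n)}$. This function is Lipschitz, which bounds all the error terms. The power is strictly concave because $s>n$, and this yields a fixed contribution from each scale. The passage from the proposition to the dimension bound uses square roots of measures, as in \cite{B87,B96,A20,CT26}.

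For Theorems \ref{thm2} and \ref{thm3} we build Cantor sets in which each ball carries a parameter $\xi\in[0,1]$. When $\xi=0$, the $s$-density of harmonic measure increases in every child of the ball. When $\xi=1$, the children imitate a set whose harmonic measure has dimension larger than $s$, and the logarithm of the density decreases on average. The imitation is justified by comparing hitting points of a single Brownian path, as in \cite[Section 7]{CS26}. The idea of adjusting parameters to correct harmonic measure comes from \cite{DJJ23}. Here, however, harmonic measure is never computed. We let each parameter depend on the density of the harmonic measure of the final set, and we solve this circular prescription with a fixed point theorem. The logarithm of the density is then a process which is bounded below and has negative drift.

\section{Preliminaries}

\subsection{Notations}
Balls are closed, $r(B)$ is the radius of $B$, $\lambda B$ is its concentric dilate, and $\B=B(0,1)$. We write $N_r(A)=\{x:\dist(x,A)\le r\}$, and $|A|$ is the Lebesgue measure of $A$. Throughout,
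$$\sigma=s-n\in(0,1].$$
Up to the end of Section \ref{sec:thm1}, and in the appendices, the constants implicit in $\lesssim$ and $\approx$ depend only on $n$. We will use the classical formula
\begin{equation}\label{locdim}
\dim\nu=\operatorname*{ess\,sup}_{x}\ \liminf_{r\to0}\frac{\log\nu(B(x,r))}{\log r},
\end{equation}
where the essential supremum refers to $\nu$. For the potential theory below, see \cite{MP10,PT26}.

\subsection{Subharmonic functions}
Let $g\ge0$ be subharmonic near $B(x,2r)$, and let $\nu=\Delta g$. By Jensen's formula, the mean of $g$ on $\partial B(x,2r)$ is $g(x)+c_n\int_0^{2r}\nu(B(x,t))t^{-n}\,dt$. Therefore
\begin{equation}\label{jensen1}
\nu(B(x,r))\lesssim r^{n-1}\sup_{B(x,2r)}g,
\end{equation}
and
\begin{equation}\label{jensen2}
\sup_{B(x,r)}g\lesssim\int_0^{2r}\frac{\nu(B(x,t))}{t^n}\,dt\qquad\text{if }g(x)=0.
\end{equation}

\subsection{Capacities and equilibrium measures}
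Let $\Gamma(x)=|x|^{1-n}$. For a compact set $A$, let $e_A$ be its equilibrium measure for this kernel and let $\Ca A=e_A(A)$. Then $\Ca B(x,r)=r^{n-1}$ and $\omega_A=e_A/\Ca A$. The function
$$f_A=1-\Gamma*e_A$$
is nonnegative and subharmonic, it vanishes quasi-everywhere on $A$, and $\Delta f_A=c_ne_A$. For $x\notin A$, $f_A(x)$ is the probability that Brownian motion started at $x$ never hits $A$. If $A$ lies in the interior of $\B$ and Brownian motion is started uniformly on $\partial\B$, then the probability that its first hit of $A$ lies in a set $S$ is $e_A(S)$.

The Green function of a ball is comparable to $\Gamma$ on the concentric ball of half the radius. This gives the following standard estimate.

\begin{lemma}\label{lem:hit}
Let $A\subset B(z,r)$ be compact with $\Ca A\ge cr^{n-1}$, and let $M\ge1$. Brownian motion started in $B(z,Mr)$ hits $A$ before leaving $B(z,2Mr)$ with probability at least $c'(n,c,M)>0$.
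\end{lemma}

The next lemma goes back to \cite{C85}; compare \cite[Lemma 4.1]{CS26}. A proof is given in Appendix \ref{app:loc}.

\begin{lemma}\label{lem:loc}
Let $A$ be compact and let $B$ be a ball with $A\cap2B\subset B$. Then, for every $y\in\partial(\frac32B)$,
$$e_A|_B\approx f_A(y)\,e_{A\cap B}.$$
In particular, if $\omega_A(B)>0$, then $\omega_A|_B\approx\omega_A(B)\,\omega_{A\cap B}$.
\end{lemma}

\section{Sets of bounded density are small}

For $0<\delta<1$ we introduce the barrier
$$b(t)=t^s\max\big\{1,(\delta/t)^{1/2}\big\},\qquad t>0.$$
A bound by $b$ controls the $s$-density at scales above $\delta$, and allows it to grow at smaller scales.

\begin{proposition}\label{prop:key}
Let $0<\delta\le10^{-6}$. Let $g\ge0$ be subharmonic near $100\B$ and let $\nu=\Delta g$. Suppose that $G\subset\B$ is a nonempty set on which $g$ vanishes, that
\begin{equation}\label{barrier}
\nu(B(x,t))\le b(t)\qquad\text{for }x\in G,\ 0<t\le50,
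\end{equation}
and that $|N_r(G)|\le Kr^{n+1-s}$ for $\delta\le r\le1$. Then
$$\nu\big(N_{100\delta}(G)\big)^3\lesssim\frac{K^2}{\sigma\log(1/\delta)}.$$
\end{proposition}

\subsection{Setup and auxiliary objects}
Put $d(y)=\max\{\delta,\dist(y,G)\}$, a $1$-Lipschitz function. If $y\in5\B$, then $d(y)\le6$ and $B(y,d(y))\subset B(x,3d(y))$ for some $x\in G$. Since $\int_0^rb(t)t^{-n}\,dt\lesssim r^{1+\sigma}$ for $r\ge\delta$, we deduce from \eqref{barrier} and \eqref{jensen2} that
\begin{equation}\label{whitney}
\nu(B(y,d(y)))\lesssim d(y)^s,\qquad\sup_{B(y,d(y))}g\lesssim d(y)^{1+\sigma}\qquad\text{for }y\in5\B.
\end{equation}
Also $\nu(5\B)\lesssim1$. Fix a smooth radial probability density $\psi$ supported in $B(0,1/10)$, write $\psi_t=t^{-n-1}\psi(\cdot/t)$, and define the smooth function
$$h(x)=\int_{5\B}\psi_{d(y)}(x-y)\,d\nu(y).$$
We have $d(x)\approx d(y)$ whenever the integrand is not zero, and $\|\nabla\psi_t\|_1\lesssim1/t$. Hence
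\begin{equation}\label{hmass}
\int h\,dx+\int d\,|\nabla h|\,dx\lesssim\nu(5\B)\lesssim1.
\end{equation}
The following lemma is proved in Appendix \ref{app:reg}.

\begin{lemma}\label{lem:reg}
There is a smooth function $u>0$ with $\Delta u=h$ in the interior of $5\B$, such that
$$u\lesssim d^{1+\sigma}\qquad\text{and}\qquad|\nabla u|\lesssim u^{1/2}d^{(\sigma-1)/2}\qquad\text{in }3\B.$$
\end{lemma}

\subsection{Proof of Proposition \ref{prop:key}}
\mbox{}

\substep{Step 1: An upper bound for a weighted integral of $|\nabla u|^3$.}
Let $\beta=1/(1+\sigma)\in[1/2,1)$ and $w=u^\beta$. By Lemma \ref{lem:reg}, in $3\B$ we have $|\nabla u|\lesssim1$, $w\lesssim d$ and
$$|\nabla w|\lesssim u^{\beta-1/2}d^{(\sigma-1)/2}\lesssim d^{(1+\sigma)(\beta-1/2)+(\sigma-1)/2}=1.$$
Moreover,
$$\Delta w=\beta u^{\beta-1}h-\beta(1-\beta)u^{\beta-2}|\nabla u|^2,\qquad\beta(1-\beta)\ge\sigma/4.$$
Since $\Delta(\nabla u)=\nabla h$, Kato's inequality gives $\Delta|\nabla u|\ge-|\nabla h|$ in the sense of distributions. We test it against $\varphi w$, where $\varphi\ge0$ is a fixed smooth function supported in $3\B$ and equal to $1$ on $2\B$. Expanding $\Delta(\varphi w)$ and noting that $\beta u^{\beta-1}|\nabla u|=|\nabla w|$, we get
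$$\frac\sigma4\int\varphi\,u^{\beta-2}|\nabla u|^3\le\int\varphi\big(|\nabla w|\,h+w\,|\nabla h|\big)+\int|\nabla u|\big(2|\nabla\varphi||\nabla w|+w|\Delta\varphi|\big).$$
The right-hand side is $\lesssim1$ by \eqref{hmass}. On the left, $u^{\beta-2}\gtrsim d^{(1+\sigma)(\beta-2)}=d^{-1-2\sigma}$. Thus
\begin{equation}\label{upper}
\int_{2\B}\frac{|\nabla u|^3}{d^{1+2\sigma}}\,dx\lesssim\frac1\sigma.
\end{equation}

\substep{Step 2: A lower bound at each scale.}
Let $m=\nu(N_{100\delta}(G))$ and $200\delta\le r\le1/2$. Put $A_r=N_{2r}(G)\setminus N_r(G)\subset2\B$. Take a $(1/r)$-Lipschitz function $\chi\ge0$ which equals $1$ on $N_r(G)$ and vanishes outside $N_{2r}(G)$. If $y\in N_{100\delta}(G)$, then $\psi_{d(y)}(\cdot-y)$ is supported in $N_r(G)$. Therefore
$$m\le\int\chi h\,dx=-\int\nabla\chi\cdot\nabla u\,dx\le\frac1r\int_{A_r}|\nabla u|\,dx.$$
Now $|A_r|\lesssim Kr^{1-\sigma}$, and $d\approx r$ on $A_r$. By H\"older's inequality,
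$$m^3\le\frac{|A_r|^2}{r^3}\int_{A_r}|\nabla u|^3\,dx\lesssim K^2\int_{A_r}\frac{|\nabla u|^3}{d^{1+2\sigma}}\,dx.$$
There are $\approx\log(1/\delta)$ dyadic values of $r$ in our range, and the corresponding sets $A_r$ are disjoint. Summing and using \eqref{upper} proves the proposition. \qed

\section{Proof of Theorem \ref{thm1}}\label{sec:thm1}

Fix a pole $p\in\Omega$, and let $g$ be the constant multiple of $\Gamma(\cdot-p)-\Gamma*\omega^p$ for which $\Delta g=\omega:=\omega^p$ in $\R^{n+1}\setminus\{p\}$. This is the Green function, extended as a nonnegative subharmonic function. It vanishes quasi-everywhere on $\partial\Omega$. As $\omega$ does not charge polar sets, it is carried by
$$E_0=\{x\in\partial\Omega:g(x)=0\}.$$
A ball $B$ will be called admissible if it is centered in $E_0$ and $p\notin100B$.

\begin{lemma}\label{lem:decay}
There is $C_1=C_1(n)$ with the following property. Let $0<\delta<1$. Assume that $E_0\cap B(x,R)$ can be covered by $K(R/r)^s$ balls of radius $r$ whenever $x\in E_0$ and $\delta R\le r<R$, and that
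\begin{equation}\label{choice}
\sigma\log(1/\delta)\ge C_1K^8.
\end{equation}
Put $\gamma=1/\log(1/\delta)$ and
$$\Phi(B)=\omega(100B)^{1/2}\,r(B)^{(s-\gamma)/2}.$$
Then, for every admissible ball $B$, the set $E_0\cap B$ is covered by countably many admissible balls $B'$ with $r(B')\le5\delta r(B)$ and $\sum\Phi(B')\le\frac12\Phi(B)$.
\end{lemma}

\begin{proof}
Taking $C_1$ large, we have $\delta\le10^{-6}$ and $\gamma\le1/2$. Note that $\delta^{-\gamma}=e$. All the balls $B'$ will be centered in $E_0\cap B$, so that $100B'\subset100B$. In particular they are admissible, and the case $\omega(100B)=0$ is trivial. Otherwise, we rescale and multiply $g$ by a constant so that $B=\B$ and the measure $\nu=\Delta g$ satisfies
$$\nu(100\B)=\frac1{C_2K},$$
where $C_2=C_2(n)$ is large. We now define $\Phi$ with $\nu$ in place of $\omega$, which does not affect the inequality to be proved. Let $G$ be the set of $x\in E_0\cap\B$ which satisfy \eqref{barrier}.

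\substep{Step 1: Covering $G$.}
If $G\neq\varnothing$, take the balls of radius $\delta$ centered at a maximal $\delta$-separated subset of $G$. There are $\lesssim K\delta^{-s}$ of them. Their $100$-fold dilates have bounded overlap and lie in $N_{100\delta}(G)$. Also $|N_r(G)|\lesssim Kr^{n+1-s}$ for $\delta\le r\le1$. By the Cauchy--Schwarz inequality, Proposition \ref{prop:key} and \eqref{choice}, these balls satisfy
$$\sum\Phi(B')\lesssim\nu(N_{100\delta}(G))^{1/2}K^{1/2}\lesssim\Big(\frac{K^2}{C_1K^8}\Big)^{1/6}K^{1/2}=C_1^{-1/6}K^{-1/2}.$$

\substep{Step 2: Covering the other points.}
For $x\in(E_0\cap\B)\setminus G$, consider the radii $t\le50$ with $\nu(B(x,t))>b(t)$. They satisfy $t^s\le1/C_2$, and hence $t\le10^{-3}$ if $C_2$ is large. Choose one of them, $t(x)$, which exceeds half of their supremum. Then
\begin{equation}\label{stop}
\nu(B(x,t(x)))>b(t(x)),\qquad\nu(B(x,500\,t(x)))\le b(500\,t(x))\lesssim b(t(x)).
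\end{equation}
The $5r$-covering theorem provides disjoint balls $B_i=B(x_i,t_i)$, with $t_i=t(x_i)$, such that the balls $5B_i$ cover $(E_0\cap\B)\setminus G$. By \eqref{stop}, $\sum_ib(t_i)\le1/(C_2K)$.

If $t_i\le\delta$, we put $5B_i$ in our covering. In this case
$$t_i^{s-\gamma}=b(t_i)\,(t_i/\delta)^{1/2-\gamma}\,\delta^{-\gamma}\le e\,b(t_i),$$
so that $\Phi(5B_i)\lesssim b(t_i)$ by \eqref{stop}.

If $t_i>\delta$, we use instead the balls of radius $\delta$ centered at a maximal $\delta$-separated subset of $E_0\cap\B\cap5B_i$. There are $\lesssim K(t_i/\delta)^s$ of them, and their $100$-fold dilates have bounded overlap and lie in $500B_i$. By the Cauchy--Schwarz inequality they contribute
$$\sum\Phi(B')\lesssim b(t_i)^{1/2}(Kt_i^s)^{1/2}=K^{1/2}b(t_i).$$

\substep{Step 3: Conclusion.}
Altogether, $\sum\Phi(B')\lesssim(C_1^{-1/6}+C_2^{-1})K^{-1/2}$, whereas $\Phi(\B)=C_2^{-1/2}K^{-1/2}$. It remains to choose $C_2$ large, and then $C_1$ large.
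\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
We first show that the hypotheses of Lemma \ref{lem:decay} imply $\dim\omega\le s-\gamma$. Since $E_0$ is covered by countably many admissible balls, it suffices to work in one of them, $B_0$. Iterating the lemma, we obtain coverings $\mathcal F_k$ of $E_0\cap B_0$ by balls of radius at most $(5\delta)^kr(B_0)$, with
$$\sum_{B\in\mathcal F_k}\Phi(B)\le2^{-k}\Phi(B_0).$$
Each $B\in\mathcal F_k$ satisfies either $r(B)^{s-\gamma}\le\Phi(B)$ or $\omega(B)\le\Phi(B)$. By the Borel--Cantelli lemma, $\omega$-almost every point of $E_0\cap B_0$ belongs to balls of the second kind for only finitely many $k$. The points which belong to balls of the first kind for infinitely many $k$ form a set of zero $\mathcal H^{s-\gamma}$ measure. Hence $\dim\omega\le s-\gamma$.

For (a), take $\log(1/\delta)=C_1K^8/\sigma$. For (b), the covering hypothesis of the lemma holds with $K(1+\log(1/\delta))^\kappa$ in place of $K$. Since $8\kappa<1$, condition \eqref{choice} is then satisfied for $\delta$ small enough.
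\end{proof}

\section{A family of Cantor sets}

Fix $n<s_1<\alpha<D_n$. In this section and the next, $s\in(n,s_1]$, and all constants are independent of $s$.

There is a compact set $E^*\subset\frac12\B$ with $\dim\omega_{E^*}>\alpha$. Indeed, the harmonic measure of a domain, restricted to a small compact piece of its boundary, is absolutely continuous with respect to the equilibrium measure of that piece; see \cite[Lemma 2.1]{CS26}. By \eqref{locdim} and inner regularity, there is a compact set $F\subsetneq E^*$ such that
$$m:=e_{E^*}(F)>0,\qquad f_{E^*}=0\text{ on }F,\qquad e_{E^*}(B(x,t))\le C_Ft^\alpha\quad(x\in F,\ t>0).$$
Then \eqref{jensen2} gives
\begin{equation}\label{model}
f_{E^*}\lesssim C_F\,t^{\alpha-n+1}\qquad\text{on }N_t(F).
\end{equation}

A \emph{pattern} is a finite family of balls $B_j$ such that the balls $3B_j$ are pairwise disjoint and lie in the interior of $\B$. A \emph{$c$-filling} of the pattern is a union $A=\bigcup_jA_j$ of compact sets $A_j\subset B_j$ with $\Ca A_j\ge c\,r(B_j)^{n-1}$. We put $c_0=2^{-n}$.

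\subsection{Spherical layers}
For $0<\rho<1/10$, let $\mathcal S_\rho$ be the pattern of the balls $B(z,\rho)$, where $z$ runs over a maximal $7\rho$-separated subset of $\partial B(0,1/2)$.

\begin{lemma}\label{lem:layer}
For each $c\in(0,1)$ there is $\rho(c)>0$ such that, if $\rho\le\rho(c)$ and $A$ is a $c$-filling of $\mathcal S_\rho$, then
$$\Ca A\ge c_0\qquad\text{and}\qquad\omega_A(B)\approx_{n,c}\rho^n\quad\text{for all }B\in\mathcal S_\rho.$$
\end{lemma}

\begin{proof}
Let $R=\frac12+2\rho$ and $M=\max_{\partial B(0,R)}f_A$. By the maximum principle, applied inside and outside $B(0,R)$, we have $f_A(x)\le M+C(|x|-R)_+$ for all $x$. Every $x\in\partial B(0,R)$ is within distance $9\rho$ of the center of a ball of $\mathcal S_\rho$. So Lemma \ref{lem:hit} gives $f_A(x)\le(1-c')(M+C\rho)$, and thus $M\lesssim_{n,c}\rho$. Averaging $\Gamma*e_A$ over $\partial B(0,R)$ shows that $\Ca A\ge(1-M)R^{n-1}\ge c_0$ for small $\rho$.

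Given $B\in\mathcal S_\rho$, let $y$ be the point of $\frac32B$ farthest from the origin. Then
$$\rho\lesssim f_{B(0,1/2+\rho)}(y)\le f_A(y)\le M.$$
By Lemma \ref{lem:loc}, $e_A(B)\approx f_A(y)\Ca(A\cap B)\approx_{n,c}\rho^n$. Since $c_0\le\Ca A\le1$, the lemma follows.
\end{proof}

\subsection{A pattern which imitates $E^*$}

\begin{lemma}\label{lem:cloud}
Let $0<\varepsilon\le m/10$. There are a nonempty pattern $\mathcal A$, a number $\rho_1>0$ and, for each small $r>0$, a family $\mathcal C_r$ of balls of radius $\rho_1r$, such that $\mathcal A\cup\mathcal C_r$ is a pattern with the following property. For every $c_0$-filling $A$ of $\mathcal A\cup\mathcal C_r$,
$$\sum_{B\in\mathcal C_r}e_A(B)\ge m-2\varepsilon\qquad\text{and}\qquad e_A(B)\le Cr^\alpha+\varepsilon_B\quad\text{for }B\in\mathcal C_r,$$
where $\varepsilon_B\ge0$, $\sum_B\varepsilon_B\le3\varepsilon$, and $C$ depends only on $n$ and $C_F$.
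\end{lemma}

\begin{proof}
Let $(W_t)$ be Brownian motion started uniformly on $\partial\B$. For a compact set $X\subset E^*$ and small $\tau,\rho_1>0$, consider the pattern
$$\mathcal C(X,\tau)=\big\{B(z,\rho_1\tau):z\in7\rho_1\tau\,\mathbb Z^{n+1}\cap N_{2\tau}(X)\big\}.$$
The triples of its balls lie in $N_{3\tau}(X)$. A path which reaches $X$ must first enter $N_\tau(X)$ and then move a distance $\tau/2$. During this motion Lemma \ref{lem:hit} can be applied $\gtrsim1/\rho_1$ successive times. So we can fix $\rho_1=\rho_1(n,\varepsilon)$ such that, for every $c_0$-filling of $\mathcal C(X,\tau)$,
\begin{equation}\label{screen}
\mathbb P\big(W\text{ hits }X\text{ without having hit the filling earlier}\big)\le\varepsilon.
\end{equation}

Choose an open set $O\supset F$ such that $e_{E^*}(O\setminus F)\le\varepsilon$ and $E_1:=E^*\setminus O\ne\varnothing$. Let $T$ be the hitting time of $E^*$. On the event $\{W_T\in F\}$, which has probability $m$, the compact set $W([0,T])$ is disjoint from $E_1$. Hence we can fix a small $\tau<\dist(F,E_1)/10$ such that
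\begin{equation}\label{far}
\mathbb P\big(W_T\in F\text{ and }W([0,T])\cap N_{3\tau}(E_1)\ne\varnothing\big)\le\varepsilon.
\end{equation}
We set $\mathcal A=\mathcal C(E_1,\tau)$ and $\mathcal C_r=\mathcal C(F,r)$ for $r<\tau$. Let $T_A$ be the hitting time of $A$.

By \eqref{screen} and \eqref{far}, with probability at least $m-2\varepsilon$ the path hits the filling of $\mathcal C_r$ before time $T$, and does not meet any ball of $\mathcal A$ before time $T$. This proves the first assertion.

For the second one, put $\varepsilon_B=\mathbb P(T\le T_A<\infty,\ W_{T_A}\in B)$. The point $W_T$ lies in $F$, in $E_1$ or in $O\setminus F$. Applying \eqref{screen} in the first two cases, we get $\sum_B\varepsilon_B\le3\varepsilon$. Finally, $f_{E^*\cup B}\le f_{E^*}$, and so \eqref{jensen1} and \eqref{model} yield
$$\mathbb P(T_A<T,\ W_{T_A}\in B)\le e_{E^*\cup B}(B)\lesssim r^{n-1}\sup_{N_{4r}(F)}f_{E^*}\lesssim C_Fr^\alpha.\qedhere$$
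\end{proof}

\subsection{The construction}
Besides $\varepsilon$ and $r$, we will fix a large number $L$ and a small number $\theta_0>0$. Put
$$\rho=e^{-L/\sigma}.$$
For $\xi\in[0,1]$, let $\theta(\xi)=\theta_0+\xi(1-\theta_0)$ and
$$\mathcal U_\xi=\mathcal A\cup\{\theta(\xi)B:B\in\mathcal C_r\}.$$
Replace each ball of $\mathcal U_\xi$ by the image of $\mathcal S_\rho$ under the homothety which maps $\B$ onto that ball. This gives a pattern $\mathcal T_\xi$. Its balls are indexed by a finite set $I$ independent of $\xi$, and they depend continuously on $\xi$.

Let $\mathcal D$ be the set of finite words in the alphabet $I$. Given $\boldsymbol\xi=(\xi_Q)\in[0,1]^{\mathcal D}$, we define balls $B_Q$, of radius $r_Q$, as follows. We start with $B_\varnothing=\B$, and the children $B_{Qw}$, $w\in I$, form the homothetic copy of $\mathcal T_{\xi_Q}$ in $B_Q$. Let $E_k$ be the union of the balls $B_Q$ with $Q$ of length $|Q|=k$, and let
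$$E=E(\boldsymbol\xi)=\bigcap_kE_k,\qquad\omega=\omega_E.$$
Then $E$ is a Cantor set and $E\cap3B_Q\subset B_Q$. For a measure $\nu$ on $E$ we abbreviate $\nu(B_Q)$ to $\nu(Q)$. For a given $Q$ we write
$$p_w=\frac{\omega(Qw)}{\omega(Q)},\qquad R_w=\Big(\frac{r_{Qw}}{r_Q}\Big)^s,\qquad X_w=\log\frac{p_w}{R_w},\qquad S_Q=\sum_{w\in I}R_w.$$
Thus $X_w$ is the increment of the logarithm of the $s$-density of $\omega$.

\begin{proposition}\label{prop:family}
The numbers $\varepsilon,L,r,\theta_0$ and $C_*\ge1$ can be chosen, independently of $s\in(n,s_1]$, so that the following holds for all $\boldsymbol\xi$ and $Q$.
\begin{itemize}
\item[(a)] $|X_w|\le C_*$ for all $w\in I$.
\item[(b)] If $\xi_Q=0$, then $X_w\ge0$ for all $w\in I$.
\item[(c)] If $\xi_Q=1$, then $\sum_wp_w\max\{X_w,-\log S_Q\}\le-1$.
\item[(d)] $\omega(Q)$ is a continuous function of $\boldsymbol\xi$ in the product topology.
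\end{itemize}
\end{proposition}

\begin{proof}
The parameters are chosen in the order $\varepsilon,L,r,\theta_0$. The number $\varepsilon$ will depend only on $n$, $m$ and $\eta:=(\alpha-s_1)/3$. It determines $\mathcal A$ and $\rho_1$.

\substep{Step 1: Capacities.}
Let $c_1=c_0\,r(B)^{n-1}$, where $B$ is any ball of $\mathcal A$. Every $c_0$-filling of $\mathcal U_\xi$ has capacity at least $c_1$. We require $e^{-L}\le\rho(c_1)$. Then $\rho\le\rho(c_1)$, and every $c_1$-filling of $\mathcal S_\rho$ has capacity at least $c_0$ by Lemma \ref{lem:layer}. We apply these two facts alternately to $E_k$, starting from the last generation, and then let $k\to\infty$. Capacity is continuous along decreasing sequences of compact sets. So, after rescaling $B_Q$ to $\B$, the set $E\cap B_Q$ becomes a $c_0$-filling $A$ of $\mathcal U_{\xi_Q}$, with $c_1\le\Ca A\le1$. Likewise, the part of $A$ in each ball of $\mathcal U_{\xi_Q}$ is a rescaled $c_1$-filling of $\mathcal S_\rho$.

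For $B\in\mathcal U_{\xi_Q}$, let $I(B)\subset I$ index the balls of $\mathcal T_{\xi_Q}$ contained in $B$. Lemma \ref{lem:loc} gives
\begin{equation}\label{pB}
\sum_{w\in I(B)}p_w\approx_n\frac{e_A(B)}{\Ca A}.
\end{equation}
A second application of that lemma, together with Lemma \ref{lem:layer}, gives $p_w\approx_{n,c_1}e_A(B)\rho^n$ for $w\in I(B)$. Since $\rho^{n-s}=e^L$, we obtain
\begin{equation}\label{XB}
X_w=\log\frac{e_A(B)}{r(B)^s}+L+O(1),\qquad w\in I(B),
\end{equation}
where the error term is bounded in terms of $n$ and $c_1$.

\substep{Step 2: Proof of (b).}
Let $B\in\mathcal U_0$, let $\widehat B\in\mathcal A\cup\mathcal C_r$ be the concentric ball before shrinking, and take $y\in\partial(\frac32\widehat B)$. The probability that Brownian motion from $y$ avoids all balls of $\mathcal A$ is at least some $c_2>0$ which depends only on $\mathcal A$. Whatever the value of $r$, we can then take $\theta_0$ so small that the probability of hitting one of the remaining balls of $\mathcal U_0$ is at most $c_2/2$. Thus $f_A(y)\ge c_2/2$. By Lemma \ref{lem:loc}, applied to $\widehat B$,
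$$e_A(B)\gtrsim_nc_2\,r(B)^{n-1}\ge c_2\,r(B)^s.$$
In view of \eqref{XB}, we can now fix $L$, independently of $r$, so that (b) holds.

\substep{Step 3: Proof of (c).}
Here $\mathcal U_1=\mathcal A\cup\mathcal C_r$. Put $\ell=\log(1/r)$, and let $C'$ denote constants independent of $r$. With the notation of Lemma \ref{lem:cloud}, call $B\in\mathcal C_r$ light if $e_A(B)\le2Cr^\alpha$, and heavy otherwise. A heavy ball satisfies $e_A(B)\le2\varepsilon_B$. So the heavy balls have total $e_A$-measure at most $6\varepsilon$, and the light ones at least $m-8\varepsilon\ge m/5$. By \eqref{pB}, there are $c_3,C_3>0$ depending only on $n$ such that
$$\sum_{\text{light}}p_w\ge\frac{c_3m}{\Ca A},\qquad\sum_{\text{heavy}}p_w\le\frac{C_3\varepsilon}{\Ca A}.$$
We take $\varepsilon\le m/10$ with $4C_3\varepsilon\le c_3m\eta$.

Using \eqref{XB} and the trivial bound $e_A(B)\le r(B)^{n-1}$, we see that for small $r$
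$$X_w\le\begin{cases}-3\eta\ell+C'\le-2\eta\ell&\text{in the light balls,}\\ 2\ell+C'&\text{in the heavy balls,}\\ C'&\text{in the balls of }\mathcal A.\end{cases}$$
In particular, $S_Q=\sum_wp_we^{-X_w}\ge c_3m\,e^{2\eta\ell}\ge e^{\eta\ell}$ for small $r$. Consequently,
$$\sum_wp_w\max\{X_w,-\log S_Q\}\le\frac{(-c_3m\eta+2C_3\varepsilon)\,\ell}{\Ca A}+C'\le-\frac{c_3m\eta}2\,\ell+C'.$$
We fix $r$ so that this is at most $-1$, and then $\theta_0$ as in Step 2.

\substep{Step 4: Proof of (a).}
For any value of $\xi_Q$, the set $A$ is contained in the union of the balls of the pattern $\mathcal A\cup\mathcal C_r$, which is now fixed. Hence $f_A(y)$ is bounded below for $y\in\partial(\frac32\widehat B)$. By Lemma \ref{lem:loc}, $e_A(B)$ is bounded above and below by positive constants, and so is $r(B)$. Then (a) follows from \eqref{XB}.

\substep{Step 5: Proof of (d).}
Let $k>|Q|$ and start Brownian motion in $E_k\cap B_Q$. The double of each ball of the construction lies in its parent. Applying Lemma \ref{lem:hit} to the successive ancestors, we find that the path hits $E$ before leaving $2B_Q$ with probability at least $1-\zeta_k$, where $\zeta_k=(1-c)^{k-|Q|}$ and $c=c(n,c_1)>0$. Hence $e_E(B_Q)\ge(1-\zeta_k)e_{E_k}(B_Q)$. This holds for all words of the same length, and $\Ca E\le\Ca E_k\le1$. It follows that
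$$|e_E(B_Q)-e_{E_k}(B_Q)|\le\zeta_k.$$
Now $E_k$ is a finite union of disjoint balls which depend continuously on finitely many parameters, so $e_{E_k}(B_Q)$ is continuous in $\boldsymbol\xi$. By uniform convergence, so is $e_E(B_Q)$. It remains to divide by $\Ca E=e_E(B_\varnothing)\ge c_1$.
\end{proof}

From now on, constants may depend on the parameters just fixed. For $x\in E$ and $0<t<2$, let $Q(x,t)$ be the longest word $Q$ with $x\in B_Q$ and $2r_Q>t$.

\begin{lemma}\label{lem:balls}
Let $\nu$ be a measure on $E$ such that the numbers $Z_Q=\log(\nu(Q)/r_Q^s)$ satisfy $|Z_{Qw}-Z_Q|\le C_*$ for all $Q$ and $w$. Then
$$\nu(B(x,t))\approx e^{Z_{Q(x,t)}}\,t^s\qquad\text{for }x\in E,\ 0<t<2.$$
\end{lemma}

\begin{proof}
Let $Q=Q(x,t)$. Then $B(x,t)\subset3B_Q$, and so $E\cap B(x,t)\subset B_Q$. The children of $B_Q$ have radius $\approx\rho r_Q$ and measure $\approx e^{Z_Q}(\rho r_Q)^s$. Their centers form nets of mesh $\approx\rho r_Q$ on a bounded number of spheres of radius $\approx r_Q$. The child which contains $x$ has diameter at most $t$. Thus the number of children which meet $B(x,t)$, and the number of those contained in it, are both $\approx(t/\rho r_Q)^n$. This gives $\nu(B(x,t))\approx e^{Z_Q}t^n(\rho r_Q)^\sigma$. Finally $(\rho r_Q)^\sigma\approx t^\sigma$, because $\rho r_Q\lesssim t\lesssim r_Q$ and $\rho^\sigma=e^{-L}$.
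\end{proof}

\section{Proof of Theorems \ref{thm2} and \ref{thm3}}

In both proofs we prescribe each $\xi_Q$ as a continuous function, with values in $[0,1]$, of finitely many of the numbers $\omega(Q')$ and $r_{Q'}$. By Proposition \ref{prop:family}(d), such a prescription defines a continuous map from $[0,1]^{\mathcal D}$ into itself. The Schauder--Tychonoff theorem provides a fixed point, that is, a set $E$ which obeys the prescription with respect to its own harmonic measure.

We regard $(E,\omega)$ as a probability space. For $x\in E$, let $Q_k=Q_k(x)$ be the word of length $k$ with $x\in B_{Q_k}$. Let $\mathcal G_k$ be the finite algebra generated by $Q_k$, and write $Z_k$ for $Z_{Q_k}$. Put $a=1/(2C_*^2)$. Since $e^y\le1+y+y^2$ for $|y|\le1$, every random variable $U$ satisfies
\begin{equation}\label{expmom}
|U|\le C_*\ \text{ and }\ \E U\le-1\quad\Longrightarrow\quad\E e^{aU}\le1-a/2.
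\end{equation}

\begin{proof}[Proof of Theorem \ref{thm2}]
Take $s_1=s$ and $Z_Q=\log(\omega(Q)/r_Q^s)$, so that $Z_0=0$. Let $\kappa=2/a$, and let $H>0$ be a large constant. Define
$$b_k=\max\Big\{0,\ \max_{0\le j<k}\big(Z_j-\kappa\log(1+k-j)-H\big)\Big\},$$
with $b_0=0$. This number depends only on $Q_k$. Our prescription is
$$\xi_{Q_k}=\min\{1,(Z_k-b_k)_+\}.$$

\substep{Step 1: Lower bounds at every point.}
We claim that $Z_k\ge b_k-C_*$ for all $k$. Observe that $b_{k+1}\le\max\{b_k,Z_k\}$. If $Z_k\le b_k$, then $\xi_{Q_k}=0$, and Proposition \ref{prop:family}(b) gives $Z_{k+1}-b_{k+1}\ge Z_k-b_k$. If $Z_k>b_k$, then $b_{k+1}\le Z_k\le Z_{k+1}+C_*$. The claim follows by induction. Thus
$$Z_k\ge-C_*,\qquad Z_k\ge Z_j-\kappa\log(1+k-j)-H-C_*\quad\text{for }j<k.$$
The lengths of $Q(x,t)$ and $Q(x,R)$ differ by $\lesssim\log(eR/t)$ when $t<R$. So Lemma \ref{lem:balls} yields, for $x\in E$ and $0<t<R<2$,
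\begin{equation}\label{lowerE}
\omega(B(x,t))\gtrsim t^s,\qquad\frac{\omega(B(x,t))}{\omega(B(x,R))}\gtrsim\Big(\frac tR\Big)^s\Big(\log\frac{eR}t\Big)^{-\kappa}.
\end{equation}
As $\operatorname{diam}E<2$, the second inequality extends to all $0<t<R$.

Let $\{y_i\}$ be a maximal $t$-separated subset of $E\cap B(x,R)$. The balls $B(y_i,t/3)$ are disjoint and lie in $B(x,2R)$, and $B(x,2R)\subset B(y_i,3R)$. Hence \eqref{lowerE} bounds their number by a constant multiple of $(R/t)^s\log^\kappa(eR/t)$. That is, $E$ is $(s,K,\kappa)$-homogeneous for some $K$.

\substep{Step 2: Upper bounds at almost every point.}
Let $V_k=e^{aZ_k}$ and $C_4=e^{a(1+C_*)}$. If $Z_k\ge b_k+1$, then $\xi_{Q_k}=1$, and Proposition \ref{prop:family}(c) and \eqref{expmom} give $\E[V_{k+1}|\mathcal G_k]\le(1-a/2)V_k$. Otherwise, $V_{k+1}\le C_4e^{ab_k}$. Choose $H$ so that $C_4e^{-aH}\le a/4$. Since $a\kappa=2$, in both cases
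$$\E[V_{k+1}|\mathcal G_k]\le\Big(1-\frac a2\Big)V_k+C_4+\frac a4\sum_{j<k}\frac{V_j}{(1+k-j)^2}.$$
Fix $i\ge0$. For $k\ge i$, the sequence $v_k=\E[V_k|\mathcal G_i]$ satisfies the same recursive inequality. Because $\sum_{l\ge2}l^{-2}<1$, induction shows that $v_k\le\max\{v_0,\dots,v_i,4C_4/a\}$. Taking upper limits in the inequality, we then get
\begin{equation}\label{limsup}
\limsup_{k\to\infty}\E[V_k|\mathcal G_i]\le4C_4/a\qquad\text{for every }i.
\end{equation}

The case $i=0$ and the Borel--Cantelli lemma show that, almost surely, $V_k\le k^2$ for all large $k$. Hence $Z_k=O(\log k)$. By Lemma \ref{lem:balls}, $\log\omega(B(x,t))/\log t\to s$ almost everywhere, and so $\dim\omega=s$. Since $\dim\omega\le\dim_{\mathcal H}E\le\dim_AE\le s$, the three dimensions coincide.

\substep{Step 3: Packing measure.}
By \eqref{limsup} and Fatou's lemma, $\E[\liminf_kV_k|\mathcal G_i]\le4C_4/a$ for all $i$. Letting $i\to\infty$, the martingale convergence theorem gives $\liminf_kV_k\le4C_4/a$ almost surely. Combining this with Lemma \ref{lem:balls} and \eqref{lowerE}, we see that the lower density $\liminf_{t\to0}\omega(B(x,t))/t^s$ is $\gtrsim1$ at every point of $E$, and $\lesssim1$ at $\omega$-almost every point. By the density theorem for packing measure \cite[Theorem 6.11]{M95}, the first fact implies $\mathcal P^s|_E\lesssim\omega$, and the second one implies $\omega\lesssim\mathcal P^s|_E$.
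\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
The lower bound is Theorem \ref{thm1}(a) with $K\approx C_0^2$, applied to the unbounded component of the complement of $E$.

For the upper bound, let $J\ge1$; the constants below are independent of $J$. We define a probability measure $\mu$ on $E$ which imitates $\omega$ as long as its density is at most $e^J$. Put $\mu(\varnothing)=1$, and recursively
$$Z_Q=\log\frac{\mu(Q)}{r_Q^s},\qquad\chi_Q=\min\{1,(Z_Q-J)_+\},$$
$$q_w=(1-\chi_Q)\,p_w+\chi_Q\,\frac{R_w}{S_Q},\qquad\mu(Qw)=q_w\,\mu(Q).$$
Our prescription is now $\xi_Q=\min\{1,(Z_Q)_+\}$.

\substep{Step 1: Ahlfors regularity.}
The increment
$$Z_{Qw}-Z_Q=\log\big((1-\chi_Q)e^{X_w}+\chi_Q/S_Q\big)$$
lies between $X_w$ and $-\log S_Q$. Since $S_Q=\sum_wp_we^{-X_w}$, its absolute value is at most $C_*$. If $Z_Q\le0$, then $\xi_Q=\chi_Q=0$ and the increment is nonnegative. If $Z_Q\ge J+1$, then $\xi_Q=\chi_Q=1$ and the increment equals $-\log S_Q$, which is negative by Proposition \ref{prop:family}(c). Therefore
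$$-C_*\le Z_Q\le J+1+C_*\qquad\text{for all }Q.$$
By Lemma \ref{lem:balls}, $t^s\lesssim\mu(B(x,t))\lesssim e^Jt^s$ for $x\in E$ and $0<t<2$. It follows that $e^{-J}\mu\lesssim\mathcal H^s|_E\lesssim\mu$. Hence $E$ is $(s,C_5e^J)$-Ahlfors regular for some constant $C_5$.

\substep{Step 2: The dimension of $\omega$.}
If $Z_k\ge1$, then $\xi_{Q_k}=1$, and Proposition \ref{prop:family}(c) gives $\E[Z_{k+1}-Z_k|\mathcal G_k]\le-1$. Recall that expectations refer to $\omega$. By \eqref{expmom}, the variables $V_k=e^{aZ_k}$ satisfy in all cases
$$\E[V_{k+1}|\mathcal G_k]\le(1-a/2)V_k+C_4,$$
with $C_4=e^{a(1+C_*)}$. They are uniformly bounded, so the strong law for martingale differences gives $\sum_{j<k}(V_{j+1}-\E[V_{j+1}|\mathcal G_j])=o(k)$ almost surely. Summing the last inequality, we obtain $\limsup_k\frac1k\sum_{j<k}V_j\le2C_4/a$ almost surely. Consequently, the number $M_k$ of indices $j<k$ with $Z_j>J$ satisfies
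$$\limsup_{k\to\infty}M_k/k\lesssim e^{-aJ}\qquad\text{almost surely}.$$

When $Z_j\le J$ we have $p_w=q_w$, and in any case $p_w/q_w\le e^{2C_*}$. Hence
$$\log\omega(Q_k)\le\log\mu(Q_k)+2C_*M_k\le s\log r_{Q_k}+J+1+C_*+2C_*M_k.$$
Moreover $r_{Q_k}\le\rho^k$, that is, $\log(1/r_{Q_k})\ge kL/\sigma$. Finally, $\omega(B(x,t))\le\omega(Q(x,t))$ and $\log r_{Q(x,t)}/\log t\to1$ as $t\to0$. So the lower local dimension of $\omega$ is at least $s-C\sigma e^{-aJ}$ almost everywhere, and by \eqref{locdim},
$$s-\dim\omega\lesssim(s-n)\,e^{-aJ}.$$
Choosing $J=\log(C_0/C_5)$ completes the proof.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:reg}}\label{app:reg}

Let $\Gamma_0$ be the multiple of $\Gamma$ with $-\Delta\Gamma_0=\delta_0$, and put $k_t=\Gamma_0-\Gamma_0*\psi_t$. By Newton's theorem, $k_t$ is nonnegative and supported in $B(0,t/10)$. Also $\int k_t\approx t^2$ and $\Delta k_t=\psi_t-\delta_0$. Define
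$$u(x)=\delta^{1+\sigma}+g(x)+\int_{5\B}k_{d(y)}(x-y)\,d\nu(y).$$
Then $\Delta u=h$ in the interior of $5\B$. After a modification on a null set, $u$ is smooth there and $u\ge\delta^{1+\sigma}$.

Let $x\in4\B$ and $d=d(x)$. If $|z-x|\le d/10$ and $|z-y|\le d(y)/10$, then $d(y)\approx d$ and $y\in B(x,d)$. By \eqref{whitney},
$$h(x)+d\,|\nabla h(x)|\lesssim d^{-n-1}\nu(B(x,d))\lesssim d^{\sigma-1}.$$
Since $u$ is subharmonic, it is at most its mean over $B(x,d/10)$. So \eqref{whitney} also gives
$$u(x)\lesssim d^{1+\sigma}+d^{-n-1}\,d^2\,\nu(B(x,d))\lesssim d^{1+\sigma}.$$

Now let $x\in3\B$. The preceding bounds hold on $B(x,d/10)\subset4\B$, and interior estimates for the Poisson equation yield $|\nabla^2u|\lesssim d^{\sigma-1}$ on $B(x,d/20)$. Taylor's formula in the direction $-\nabla u(x)$ then gives
$$0\le u(x)-t\,|\nabla u(x)|+Ct^2d^{\sigma-1}\qquad\text{for }0<t\le d/20.$$
Because $u(x)\lesssim d^{1+\sigma}$, we may take $t=c\,(u(x)d^{1-\sigma})^{1/2}$ with $c=c(n)$ small. This proves the gradient estimate. \qed

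\section{Proof of Lemma \ref{lem:loc}}\label{app:loc}

Write $A'=A\cap B$. For $z\in2B\setminus B$, let $\pi_z$ be the distribution of the first hit of $A'$ by Brownian motion started at $z$ and killed on leaving $2B$. For each Borel set $S$, the function $z\mapsto\pi_z(S)$ is nonnegative and harmonic in the open annulus. By Harnack's inequality, $\pi_z\approx\pi_y$ for all $z\in\partial(\frac32B)$.

Start Brownian motion uniformly on a large sphere, and decompose its path at the successive visits to $\partial(\frac32B)$ which are separated by visits to $\partial(2B)$. By the strong Markov property, $e_A|_B$ is a superposition of the measures $\pi_z$, $z\in\partial(\frac32B)$. It is therefore comparable to a constant multiple of $\pi_y$. The same is true of $e_{A'}$, so it only remains to compare the total masses.

In $\frac32B$ we have the Riesz decomposition
$$f_A=P-\int_BG(\cdot,z)\,de_A(z).$$
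Here $G$ is the Green function of $\frac32B$, which is comparable to $\Gamma$ on $B\times B$, and $P$ is the Poisson integral of $f_A$. By Harnack's inequality, $f_A\approx f_A(y)$ on $\partial(\frac32B)$, and so $P\approx f_A(y)$. We integrate against $e_{A'}$. Quasi-everywhere on $A'$ we have $f_A=0$ and $\Gamma*e_{A'}=1$, and equilibrium measures do not charge polar sets. Hence
$$f_A(y)\Ca A'\approx\int_B\Gamma*e_{A'}\,de_A=e_A(B).\qquad\qed$$

\end{document}
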